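\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NZ}{N_{\ZZ}}
\newcommand{\supp}{\operatorname{supp}}

\title[Integer sums-of-squares formulas]{Reversible systems, sparse registers, and integer
sums-of-squares formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for large $n$, the product of two sums of $n$ squares is a sum of at most
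$n^{2-c/(\log\log n)^{22}}$ squares of bilinear forms with coefficients $0,\pm1$, where
$c>0$ is an absolute constant. This improves the Hurwitz--Radon bound $O(n^2/\log n)$ for
Hurwitz's problem over the integers by a factor of $\exp((\log n)^{1-o(1)})$. The formulas
come from sign rules of Clifford type on a family of subspaces that varies from point to
point in a binary vector space. We construct such families from unitriangular matrices and
low-density parity-check codes.
\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to construct short identities of the form
\begin{equation}\label{eq:sos}
(X_1^2+\dots+X_n^2)(Y_1^2+\dots+Y_n^2)=f_1^2+\dots+f_N^2,
\end{equation}
in which the $f_i$ are bilinear forms in $X$ and $Y$ with integer coefficients. We write
$\NZ(n)$ for the least possible $N$. The problem of finding such identities goes back to
Hurwitz \cite{Hur1}, who proved that $N=n$ is possible only for $n=1,2,4,8$; see
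\cite{Sh} for its history. Expanding the product gives $\NZ(n)\le n^2$. The identities of
Hurwitz and Radon \cite{Hur2,Rad}, which come from modules over Clifford algebras, improve
this to $\NZ(n)=O(n^2/\log n)$. In the other direction, Hrube\v{s}, Wigderson and
Yehudayoff proved that $\NZ(n)=\Omega(n^{6/5})$ \cite{HWY2}, and they linked the analogous
problem over $\CC$ to lower bounds for noncommutative circuits \cite{HWY1}.

Much shorter identities are now known with complex coefficients. Hrube\v{s} \cite{Hr}
obtained $N=O(n^{1.62})$, and the exponent has since been lowered to $\sqrt2+o(1)$ (see
\cite[Theorem~35 and Remark~36]{Ga}). The identity of \cite{Ga} has integer coefficients,
but its right-hand side is a sum of \emph{products} of pairs of bilinear forms, and the
conversion of products into squares uses $\sqrt{-1}$. The coefficients do matter: Zhang
and Zhu \cite{ZZ1} found a size of formula that exists over $\CC$ but not over $\RR$. We
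know of no published improvement on the order $n^2/\log n$ over $\ZZ$.

We show that the Hurwitz--Radon order of growth is far from optimal. Our main result,
Theorem~\ref{thm:main}, is that there is a constant $c>0$ such that
\[
\NZ(n)\le n^{2-c/(\log\log n)^{22}}\qquad\text{for all large $n$.}
\]
So the saving over $n^2$ is at least $\exp((\log n)^{1-o(1)})$. Since the identities have
integer coefficients, they hold over every commutative ring. We do not obtain a saving of
a fixed power of $n$, and we have made no attempt to optimise the number $22$.

Integer formulas correspond to consistently signed intercalate matrices (see \cite{Yu} and
\cite[Chapter~13]{Sh}), and a standard source of these is a sign twist of the group algebra
of a vector space $M$ over $\FF_2$ \cite{HHZ,LMO,Yu}. We also index the variables by such a
space, and group the products $X_zY_{z'}$ according to $y=z+z'$. We then split the group
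belonging to $y$ into cosets of a subspace $L_y$ that depends on $y$. The cross terms
cancel if the family $(L_y)$ has a symmetry that we call reversibility and carries suitable
signs. The task is to make $\dim L_y$ large for almost all $y$ while keeping $\dim M$
small.

Our subspaces $L_y$ embed in a fixed space $\FF_2^r$, and the signs have to produce the
function that is $1$ at every nonzero $t\in\FF_2^r$. This function has degree $r$. A
calculation with unitriangular matrices produces any product of $q$ linear forms using
$O(q^3)$ dimensions, which is affordable only when $q$ is very small. We therefore look for
the first nonzero coordinate of $t$ by means of short linear hashes of the initial
segments of $t$. Sometimes a hash vanishes by accident, and we correct these accidents
exactly, one dyadic scale at a time. The corrections are read off from the syndrome of a
low-density parity-check code. The main difficulty is that every point of $M$ has to be
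used, whereas the syndrome of a random word cannot be decoded. We overcome it with
\emph{sparse registers}: functions on $M$ that follow a prescribed update rule and yet
vanish at almost every point.

Several of our tools are borrowed. Computing by means of matrix products, in registers
with arbitrary initial contents, is the idea of Barrington \cite{Ba} and of Ben-Or and
Cleve \cite{BC}. The codes are those of Gallager \cite{Gal} and of Reed and Solomon
\cite{RS}. The use of expansion to control errors, including errors in the check bits,
comes from \cite{SS,Sp}, and our hashes are a variant of Schulman's tree codes \cite{Sch}.
Linear codes were used by Alon, Moitra and Sudakov \cite{AMS} for the related problem of
splitting nearly complete graphs into large induced matchings.

\smallskip

Section~\ref{sec:background} fixes notation and proves the two facts about codes that we
use. In Section~\ref{sec:systems} we define reversible systems and turn them into integer
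formulas (Proposition~\ref{prp:formula}). Section~\ref{sec:registers} constructs registers
for products of linear forms, and then sparse registers (Proposition~\ref{prp:sparse}). In
Section~\ref{sec:detectors} we combine sparse registers into a system that corrects one
hash (Theorem~\ref{thm:detector}). Section~\ref{sec:main} assembles these systems and
proves the bound on $\NZ(n)$. Section~\ref{sec:conj} states what is left open.

\section{Background}\label{sec:background}

\subsection*{Notation}
Vector spaces are finite-dimensional over $\FF_2$, and the words \emph{linear} and
\emph{dimension} always refer to $\FF_2$, even when a larger field is present. For a
statement $S$, we write $[S]\in\FF_2$ for $1$ if $S$ holds and $0$ if not; commas inside
the brackets mean ``and''. The \emph{weight} $|e|$ of a vector $e$ is the size of its
support $\supp e$. We write $\EE$ for the average over a uniformly random point of the
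space under discussion. Logarithms are to base $2$, and the constants implied by
$O(\cdot)$ are absolute.

\subsection*{Sums-of-squares formulas}
Suppose that $1\le m\le n$. Split the $X_i$, and likewise the $Y_i$, into
$\lceil n/m\rceil$ groups of at most $m$ variables, and apply a formula for $m$ variables
to each pair of groups. This gives
\begin{equation}\label{eq:tiling}
\NZ(n)\le\lceil n/m\rceil^2\,\NZ(m)\le 4n^2\,\frac{\NZ(m)}{m^2}.
\end{equation}

\subsection*{Codes}
Both of the following lemmas are standard. We prove them in the exact form that we need.

\begin{lem}[cf.\ \cite{Gal,SS}]\label{lem:ldpc}
Let $n\ge1$ and $m=2^{12}n$. There is an $(m/2)\times m$ matrix $H$ over $\FF_2$, with $16$
ones in each row and $8$ ones in each column, such that $|He|\ge|e|$ whenever $|e|\le n$.
\end{lem}
\begin{proof}
Choose eight independent uniformly random partitions of $\{1,\dots,m\}$ into sets of size
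$16$, and let the rows of $H$ be the indicator vectors of the parts. Fix $e$ of weight $w$
with $1\le w\le n$. In each partition, reveal the parts containing the elements of
$\supp e$ one at a time, and call a step a \emph{collision} if the part has been revealed
before. There are $8w$ steps. Given the earlier steps, each is a collision with probability
at most $15w/(m-w)\le16w/m$.

If $|He|<w$, then fewer than $w$ rows meet $\supp e$ exactly once. So fewer than $9w/2$
rows meet $\supp e$ at all, and there are at least $3w$ collisions. The probability that
this happens for some $e$ of weight $w$ is at most
\[
(3m/w)^w\,2^{8w}\,(16w/m)^{3w}=\big(3\cdot2^{20}(w/m)^2\big)^w\le(3/16)^w .
\]
The sum of these bounds over $w\ge1$ is less than $1$.
\end{proof}

\begin{lem}[cf.\ \cite{RS}]\label{lem:rs}
Let $a,m\ge1$ be integers with $m\le2^a$, let $\kappa>0$ be real, and let $U$ be a vector
space with $\dim U\le a\kappa$. There are $m$ linear maps $U\to\FF_2^a$ such that fewer
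than $\kappa$ of them vanish at any given nonzero element of $U$.
\end{lem}
\begin{proof}
Embed $U$ linearly in the space of polynomials over $\FF_{2^a}$ of degree less than
$\lceil\kappa\rceil$, and evaluate at $m$ distinct points. A nonzero polynomial in this
space has at most $\lceil\kappa\rceil-1<\kappa$ roots.
\end{proof}

\section{Reversible systems and sums of squares}\label{sec:systems}

In this section we reduce the construction of integer formulas to a problem about families
of subspaces. We then describe a way of combining such families.

\begin{dfn}
A \emph{reversible system}, or just a \emph{system}, on a vector space $M$ is a family
$(L_y)_{y\in M}$ of subspaces of $M$ such that
\[
d\in L_y\quad\Longrightarrow\quad d\in L_{y+d}.
\]
Its \emph{dimension} is $\dim M$. If $d\in L_y$, we call $(y,d)$ a \emph{move} from $y$ to
$y+d$, and we call $(y+d,d)$ its \emph{reverse}. A \emph{signing} $h$ is a family of linear
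maps $h_y:L_y\to\FF_2$. Its \emph{flux} along a move is
\[
\partial h(y,d)=h_y(d)+h_{y+d}(d).
\]
The signing is \emph{consistent} if $\partial h(y,d)=1$ for every move with $d\ne0$.
\end{dfn}

No regularity is required of $L_y$ or $h_y$ as functions of $y$.

\begin{prp}\label{prp:formula}
If a system $(L_y)_{y\in M}$ has a consistent signing, then
\[
\NZ(|M|)\le|M|^2\;\EE\,2^{-\dim L_y}.
\]
\end{prp}
\begin{proof}
Take variables $X_z$ and $Y_z$ for $z\in M$. For each $y\in M$ and each coset $C$ of $L_y$,
choose $z_0\in C$ and put
\[
f_{y,C}=\sum_{z\in C}(-1)^{h_y(z+z_0)}X_zY_{z+y}.
\]
The number of these forms is $\sum_y|M|\,2^{-\dim L_y}$. Since each $h_y$ is linear,
\[
\sum_{y,C}f_{y,C}^2=\sum_{z\in M}\ \sum_{y\in M}\ \sum_{d\in L_y}
(-1)^{h_y(d)}X_zX_{z+d}Y_{z+y}Y_{z+y+d}.
\]
For fixed $z$, a move with $d\ne0$ and its reverse contribute the same monomial with
opposite signs. The remaining terms have $d=0$, and their sum is
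$\big(\sum_zX_z^2\big)\big(\sum_zY_z^2\big)$.
\end{proof}

\begin{example}
Let $M=\FF_2^m$, let $L_y=M$ for all $y$, and put $h_y(d)=\sum_{j\le i}y_id_j$. This is the
sign rule for multiplying monomials in $m$ anticommuting square roots of $-1$; that is, in
the graded tensor product of $m$ Clifford algebras with one generator each. The flux is
$\binom{|d|+1}{2}$ modulo $2$. So $h$ is consistent for $m=1,2$, and we recover the two-
and four-square identities.

In general, if $L_y=L$ for all $y$, then a consistent signing restricts to one on the
space $L$, and gives $\NZ(|L|)\le|L|$. Hurwitz's theorem then forces $\dim L\le3$. So the
subspaces have to vary.
\end{example}

We will obtain a consistent signing by adding up signings with simpler fluxes. To compare
moves in different systems, we attach labels to them.

\begin{dfn}
A system on $M$ is \emph{labelled by} a vector space $\Lambda$ if it comes with a linear
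map $\lambda:M\to\Lambda$. The \emph{label} of a move $(y,d)$ is $\lambda(d)$, and the
\emph{defect} at $y$ is
\[
\delta(y)=\dim\Lambda-\dim\lambda(L_y).
\]
The system is \emph{regular} if $\lambda$ maps every $L_y$ bijectively onto $\Lambda$.
\end{dfn}

Let $\Lambda$ be a vector space. Suppose that for each $i$ in a finite set we have a system
$(L^i_y)_{y\in M_i}$ with label map $\lambda_i:M_i\to\Lambda_i$ and defect $\delta_i$, and
a linear map $\alpha_i:\Lambda\to\Lambda_i$. Put $M=\Lambda\oplus\bigoplus_iM_i$, let
$\lambda:M\to\Lambda$ be the projection, and write $y_i$ for the component of $y\in M$ in
$M_i$. Define
\begin{equation}\label{eq:glue}
L_y=\big\{(t,(d_i)_i)\in M: d_i\in L^i_{y_i}\text{ and }\lambda_i(d_i)=\alpha_i(t)
\text{ for all $i$}\big\}.
\end{equation}
We call this \emph{gluing} the given systems over $\Lambda$, with \emph{inputs}
$\alpha_i(t)$.

\begin{lem}\label{lem:glue}
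The subspaces~\eqref{eq:glue} form a system labelled by $\Lambda$, whose defect satisfies
$\delta(y)\le\sum_i\delta_i(y_i)$. It is regular if all of the given systems are regular.
If $h^i$ is a signing of the $i$th system, then $h_y(d)=\sum_ih^i_{y_i}(d_i)$ is a signing
with flux $\sum_i\partial h^i(y_i,d_i)$.
\end{lem}
\begin{proof}
The conditions $d_i\in L^i_{y_i}$ are unchanged when $y$ is replaced by $y+d$, and the
other conditions do not involve $y$. So we have a system. The space $\lambda(L_y)$ is the
intersection of the spaces $\alpha_i^{-1}(\lambda_i(L^i_{y_i}))$, whose codimensions are at
most $\delta_i(y_i)$. In the regular case each $t$ determines exactly one $d_i$ for each
$i$. The formula for the flux follows from its definition.
\end{proof}

If $y$ is uniformly distributed on $M$, then its components $y_i$ are independent and
uniformly distributed. We will use this fact repeatedly.

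\section{Registers}\label{sec:registers}

Along a move, a linear function on $M$ changes by an amount that is linear in $d$. Here we
construct nonlinear functions that change by a prescribed polynomial in the label.

\begin{dfn}
Consider a system on $M$ labelled by $\Lambda$, and let $F$ be a finite field of
characteristic $2$. A function $p:M\to F$ is a \emph{register for} a function
$G:\Lambda\to F$ if $p(y+d)=p(y)+G(\lambda(d))$ for every move $(y,d)$. It is
\emph{uniform} if it takes all values in $F$ equally often.
\end{dfn}

\begin{prp}\label{prp:product}
Let $F$ be the field of order $2^b$, and let $q$ be a power of $2$. There is a regular
system labelled by $F^q$, of dimension at most $bq^3$, with a uniform register for the
function $(t_1,\dots,t_q)\mapsto t_1\cdots t_q$.
\end{prp}
\begin{proof}
Let $T$ be the space of strictly upper triangular $(q+1)\times(q+1)$ matrices over $F$, and
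put $M=T^q$. Then $\dim M=bq^2(q+1)/2\le bq^3$. For $y=(y_1,\dots,y_q)\in M$, write
$m_i=1+y_i$, and let $\lambda(y)\in F^q$ be the superdiagonal of $y_1$. Let $L_y$ consist
of all $d\in M$ such that $d_1$ is supported on the superdiagonal and
\begin{equation}\label{eq:ladder}
d_{i+1}=m_{i+1}\,d_i\,m_i^{-1}\qquad\text{for }1\le i<q.
\end{equation}
This is a subspace, and $\lambda$ maps it bijectively onto $F^q$. Writing $m_i'=m_i+d_i$,
we see that~\eqref{eq:ladder} is equivalent to
\begin{equation}\label{eq:ladder2}
m_{i+1}^{-1}m'_{i+1}=m_i'm_i^{-1}\qquad\text{for }1\le i<q.
\end{equation}
Inverting both sides exchanges the primed and unprimed matrices. So the family $(L_y)$ is
reversible.

Fix a move $(y,d)$ with label $(t_1,\dots,t_q)$. Put $g=m_1^{-1}m_1'$, $c_i=m_i\cdots m_1$
and $c_i'=m_i'\cdots m_1'$. We claim that
\[
c_i'=c_ig^i\qquad\text{and}\qquad m_i'm_i^{-1}=c_igc_i^{-1}\qquad\text{for }1\le i\le q.
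\]
Both equations hold for $i=1$. If they hold for some $i<q$, then~\eqref{eq:ladder2} gives
$m'_{i+1}=c_{i+1}gc_i^{-1}$. Multiplying on the right by $c_i'$, and by $m_{i+1}^{-1}$,
gives the two equations for $i+1$.

The matrix $g-1=m_1^{-1}d_1$ lies in $T$ and has superdiagonal $(t_1,\dots,t_q)$. Let $E$
be the matrix unit in position $(1,q+1)$. Since $q$ is a power of the characteristic,
\[
g^q=1+(g-1)^q=1+t_1\cdots t_q\,E.
\]
Every upper unitriangular matrix $c$ satisfies $cE=Ec=E$, and so
$c_q'=c_q+t_1\cdots t_qE$. Hence the $(1,q+1)$ entry $p(y)$ of $c_q$ is a register for
$t_1\cdots t_q$. Adding $\gamma E$ to $y_q$ adds $\gamma\in F$ to $p(y)$, so $p$ is
uniform.
\end{proof}

\begin{cor}\label{cor:test}
Let $F$ be the field of order $2^b$, let $j\ge0$, and let $v:\Lambda\to\FF_2$,
$u:\Lambda\to\FF_2^a$ and $\mu_1,\dots,\mu_j:\Lambda\to F$ be linear. There is a regular
system labelled by $\Lambda$, of dimension at most $\dim\Lambda+8b(a+j+1)^3$, with a
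uniform $F$-valued register for $v\,[u=0]\,\mu_1\cdots\mu_j$.
\end{cor}
\begin{proof}
If $u^1,\dots,u^a$ are the coordinates of $u$, then $v\,[u=0]=v\prod_{i=1}^a(v+u^i)$. So our
function is a product of $a+j+1$ linear maps $\Lambda\to F$. Since $v^2=v$, we may repeat
the factor $v$ until the number $q$ of factors is a power of $2$, with $q\le2(a+j+1)$. Now
apply Lemma~\ref{lem:glue} to the single system of Proposition~\ref{prp:product}, with
these $q$ factors as its input.
\end{proof}

The next result gives a register that is almost always zero. The price is that the system
is no longer regular: at points where the register is nonzero, there may be nonzero moves
with label zero.

\begin{prp}\label{prp:sparse}
Let $16\le b\le a$. Write the elements of $\Lambda=(\FF_2\oplus\FF_2^a)^{16}$ as
$t=(v_j,u_j)_{j=1}^{16}$, and put $g(t)=\sum_jv_j[u_j=0]$. There is a system labelled by
$\Lambda$, on a space $M$ of dimension $O(a^3b)$, with a register $\sigma:M\to\FF_2$ for
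$g$ and a linear map $k:M\to\FF_{2^b}$, such that
\begin{enumerate}[(i)]
\item the defect is zero at every point;
\item if $(y,d)$ is a move with label zero and $d\ne0$, then $\sigma(y)=1$ and $k(d)\ne0$;
    and
\item the proportion of points $y$ with $\sigma(y)=1$ is at most $2^{-b}$.
\end{enumerate}
\end{prp}
\begin{proof}
Let $F=\FF_{2^b}$. Fix a linear injection $\FF_2^{16}\to F$, and let $\tau=\tau(t)$ be the
image of $(v_1,\dots,v_{16})$. If $g(t)=1$, then $\tau\ne0$. On
$\Lambda'=\Lambda\oplus F\oplus F$ consider the functions
\[
G_i(t,k_1,k_2)=g(t)\,k_i\,\tau^2\tau^4\cdots\tau^{2^{b-1}}\qquad(i=1,2).
\]
Thus $G_i=k_i/\tau$ if $g(t)=1$, and $G_i=0$ otherwise. Squaring is linear on $F$, so each
of $g$, $G_1$ and $G_2$ is a sum of $16$ functions of the kind in
Corollary~\ref{cor:test}; for $g$ we use the field $\FF_2$. Glue the resulting $48$ systems
over $\Lambda'$, with the identity as each input, and add the registers belonging to each
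function. We obtain a regular system labelled by $\Lambda'$, on a space $M$ of dimension
$O(a^3b)$, with uniform registers $p:M\to\FF_2$ and $w_1,w_2:M\to F$ for $g$, $G_1$ and
$G_2$.

We divide the points of $M$ into three types. At each point we keep only those moves whose
labels $(t,k_1,k_2)$ satisfy the linear conditions in the table below, and we define
$\sigma$ by the last column.
\[
\begin{array}{c|l|l|c}
\text{type}&\text{registers}&\text{conditions on moves}&\sigma\\ \hline
\mathrm{I}&w_1\ne0&k_1=w_1\tau,\quad k_2=(w_1+w_2)\tau&0\\
\mathrm{II}&w_1=0,\ w_2\ne0&k_1=w_2\tau&1\\
\mathrm{III}&w_1=w_2=0&k_1=k_2=0&p
\end{array}
\]
We check that the reverse of a kept move is kept, and that $\sigma$ changes by $g(t)$ along
it. If $g(t)=0$, then $p$, $w_1$ and $w_2$ do not change, and both statements are clear.
Suppose that $g(t)=1$, and let $w_i'=w_i+k_i/\tau$ be the new values of the registers. From
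a point of type~I we reach $(w_1',w_2')=(0,w_1)$. This is of type~II, and $k_1=w_2'\tau$.
From a point of type~II we reach $(w_1',w_2')=(w_2,w_2+k_2/\tau)$. This is of type~I, and
$k_1=w_1'\tau$ and $k_2=(w_1'+w_2')\tau$. From a point of type~III we reach another point
of type~III, and $p$ changes. In all three cases the reverse is kept and $\sigma$ changes.

So the kept moves form a system. Label it by the component $t$ of the old label map, and
let $k$ be the component $k_2$. The conditions in the table can be met for every $t$, which
gives~(i). If $t=0$, then $\tau=0$, so $k_1=0$, and also $k_2=0$ unless the point is of
type~II. The old system was regular, so this gives~(ii). Finally, $\sigma=1$ implies
$w_1=0$, and $w_1$ is uniform, which gives~(iii).
\end{proof}

\section{Detectors}\label{sec:detectors}

We now construct a signed system with labels $(x,u,u')$ and flux $[x\ne0,\,u=0,\,u'\ne0]$.
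This function has very large degree, but the dimension of our system will be nearly linear
in the length of the label. The result is Theorem~\ref{thm:detector}.

\subsection*{Set up}
Fix an integer $D\ge1$ and vector spaces $U$ and $U'$, and write the elements of
$\Lambda=\FF_2^D\oplus U\oplus U'$ as $(x,u,u')$. Fix integers $a,b$, put
$\kappa=(\dim\Lambda)/a$, and assume that
\begin{equation}\label{eq:hyp}
2^{27}D\le2^b,\qquad b\le a,\qquad\text{and}\qquad\kappa\le D/2 .
\end{equation}
In particular $b\ge16$. The real number $\kappa$ is allowed to be less than $1$.

Put $m_0=2^{12}D$ and $m=5\cdot2^{12}m_0$, so that $m\le2^{27}D\le2^a$. Let $H$ be the
$(m/2)\times m$ matrix given by Lemma~\ref{lem:ldpc} for $n=5m_0$. Since
$\dim\ker H\ge m/2\ge m_0$, there is a set $J\subseteq\{1,\dots,m\}$ of size $m_0$ such
that the restriction map $\ker H\to\FF_2^J$ is onto. By Lemma~\ref{lem:ldpc} for $n=D$, the
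space $\FF_2^J$ has a subspace of dimension $D$ whose nonzero elements have weight greater
than $D$. Lifting this subspace, we obtain a linear map $v:\FF_2^D\to\FF_2^m$ such that
\begin{equation}\label{eq:v}
Hv(x)=0\ \text{ for all $x$,}\qquad\text{and}\qquad
\big|v(x)|_J\big|>2\kappa\ \text{ for all $x\ne0$.}
\end{equation}

We apply Lemma~\ref{lem:rs} once to $U$ and once to $U\oplus U'$. This gives vectors
$u_1,\dots,u_m\in\FF_2^a$, where $u_j$ is a linear function of $u$ for $j\in J$ and of
$(u,u')$ for $j\notin J$, such that the set $Z=\{j:u_j=0\}$ satisfies
\begin{equation}\label{eq:Z}
|Z\cap J|<\kappa\ \text{ if $u\ne0$,}\qquad\text{and}\qquad
|Z\setminus J|<\kappa\ \text{ if $(u,u')\ne0$.}
\end{equation}

\subsection*{Decoding}
Call $e\in\FF_2^m$ \emph{admissible} if it has at most $\kappa$ nonzero entries outside
$J$, and there is $\xi\in\FF_2^D$ such that $e+v(\xi)$ has at most $\kappa$ nonzero entries
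in $J$. By~\eqref{eq:v} this $\xi$ is unique, and we denote it by $\xi(e)$. An admissible
vector has weight at most $m_0+\kappa\le2m_0$.

Fix a total order on $\FF_2^{m/2}$ in which vectors of smaller weight come first. Call
$s_0\in\FF_2^{m/2}$ \emph{reduced} if $|s_0|\le\kappa/2$ and $s_0$ is the least element of
$\{s_0+He:|e|\le4m_0\}$.

\begin{lem}\label{lem:decode}
A vector $s\in\FF_2^{m/2}$ has at most one expression $s=s_0+He$ with $s_0$ reduced and $e$
admissible. If $|s|\le\kappa/2$, then it has such an expression, and this satisfies
$|e|\le2|s|$ and $\xi(e)=0$.
\end{lem}
\begin{proof}
Suppose that $s_0+He=s_0'+He'$ are two such expressions. Since $|e+e'|\le4m_0$, neither of
$s_0,s_0'$ comes after the other. So $s_0=s_0'$, and then $|e+e'|\le|H(e+e')|=0$.

Now suppose that $|s|\le\kappa/2$. Choose $e$ of weight at most $5m_0$ for which $s_0=s+He$
is least. Then $|s_0|\le|s|$, and so $|e|\le|He|\le2|s|\le\kappa$. Hence $e$ is admissible
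with $\xi(e)=0$. If $|e'|\le4m_0$, then $|e+e'|\le5m_0$, so the choice of $e$ shows that
$s_0$ is reduced.
\end{proof}

\begin{thm}\label{thm:detector}
Under the assumptions~\eqref{eq:hyp}, there is a system labelled by $\Lambda$, on a space
$M$ of dimension $O(Da^3b)$, together with a signing $h$, a set of points called
\emph{active}, and a linear map $k:M\to\FF_{2^b}^{\,I}$ with $|I|\le2^{26}D$, such that the
following hold.
\begin{enumerate}[(i)]
\item The flux of $h$ along a move with label $(x,u,u')$ is $[x\ne0,\,u=0,\,u'\ne0]$.
\item Every move from an active point has $u=0$. If a move has $(u,u')=0$, then its two
    endpoints are both active or both inactive.
\item If $(y,d)$ is a move with label zero and $d\ne0$, then $k(d)\ne0$. If moreover $y$ is
    inactive, then $|k(d)|\le17\kappa$.
\item The defect satisfies $\EE\,2^{\delta(y)/a}\le\exp(2^{28-b}D)$.
\end{enumerate}
\end{thm}
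\begin{proof}
Let $I$ be the set of row indices of $H$. For each $i\in I$ take a copy of the system of
Proposition~\ref{prp:sparse}. Glue these copies over $\Lambda$, the input of the $i$th
being the $16$ pairs $(v(x)_j,u_j)$ for which $H_{ij}=1$. The resulting space $M$ has
dimension $a\kappa+O(Da^3b)=O(Da^3b)$, and the glued system has defect zero. Collect the
registers and the linear maps of the copies into $\sigma:M\to\FF_2^I$ and
$k:M\to\FF_{2^b}^{\,I}$. Along a move with label $(x,u,u')$ we have
\begin{equation}\label{eq:update}
\sigma(y+d)=\sigma(y)+Hw,\qquad\text{where }w_j=v(x)_j\,[j\in Z].
\end{equation}

Call $y$ \emph{decodable} if $\sigma(y)=s_0+He$ with $s_0$ reduced and $e$ admissible. By
Lemma~\ref{lem:decode} we may then write $e(y)=e$ and $\xi(y)=\xi(e)$. The active points
are the decodable points with $\xi(y)\ne0$. At a point that is not decodable we keep only
the zero move. At a decodable point $y$ we keep the moves whose labels satisfy
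\begin{itemize}
\item[(a)] $u_j=0$ for all $j\in\supp e(y)$; and
\item[(b)] if $y$ is active, then $u=0$ and $x\in\{0,\xi(y)\}$.
\end{itemize}
At each point the kept moves form a subspace.

\emph{Claim:} If $y$ is decodable and $(y,d)$ is kept, then $y+d$ is decodable, the reverse
move is kept, and
\begin{equation}\label{eq:xi}
\xi(y+d)=\xi(y)+[u=0,\,u'\ne0]\,x .
\end{equation}

If $(u,u')=0$, then $w=v(x)$, so $\sigma(y+d)=\sigma(y)$ by~\eqref{eq:v}, and the claim
follows. So suppose that $(u,u')\ne0$. Write $\sigma(y)=s_0+He(y)$ and put $e'=e(y)+w$. Then
$\sigma(y+d)=s_0+He'$. By~(a) and~\eqref{eq:update} we have $\supp e'\subseteq Z$. In
particular, by~\eqref{eq:Z}, $e'$ has fewer than $\kappa$ nonzero entries outside $J$. Once
we know that $e'$ is admissible, it follows that $y+d$ is decodable with $e(y+d)=e'$, and
that the reverse move satisfies~(a).

If $u\ne0$, then $\xi(y)=0$ by~(b), and $e'$ has fewer than $\kappa$ nonzero entries in $J$
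by~\eqref{eq:Z}. So $e'$ is admissible with $\xi(e')=0$, and (b) is vacuous at $y+d$. If
$u=0$, then $J\subseteq Z$, so $w$ agrees with $v(x)$ on $J$. Hence $e'$ is admissible with
$\xi(e')=\xi(y)+x$. By~(b), either $x=0$ or $\{\xi(y),\xi(e')\}=\{0,x\}$. In both cases the
reverse move satisfies~(b). This proves the claim.

So the kept moves form a system, and (ii) follows from~(b) and~\eqref{eq:xi}. For
$\xi\in\FF_2^D$ choose a linear map $\eta_\xi:\FF_2^D\to\FF_2$, with $\eta_0=0$ and with
$\eta_\xi(\xi)=1$ for $\xi\ne0$. Put $h_y(d)=\eta_{\xi(y)}(x)$ at decodable points, and
$h_y=0$ elsewhere. If a move has $x\ne0$, $u=0$ and $u'\ne0$, then
$\{\xi(y),\xi(y+d)\}=\{0,x\}$, and the flux is $\eta_0(x)+\eta_x(x)=1$. Every other nonzero
move has $\xi(y+d)=\xi(y)$, and so has flux $0$. This gives~(i).

For (iii), note that $y$ is decodable and that each component $d_i$ of $d$ has label zero.
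By Proposition~\ref{prp:sparse}(ii), $k(d)$ is nonzero and its support is contained in that
of $\sigma(y)$. If $y$ is inactive, then $|e(y)|\le2\kappa$, and hence
$|\sigma(y)|\le\kappa/2+8|e(y)|\le17\kappa$.

For (iv), we show that $\delta(y)\le2a|\sigma(y)|$ for every $y$. If
$|\sigma(y)|>\kappa/2$, this holds because $\delta(y)\le\dim\Lambda=a\kappa$. Otherwise
Lemma~\ref{lem:decode} shows that $y$ is decodable and inactive, with
$|e(y)|\le2|\sigma(y)|$. The only restrictions on labels at $y$ are then the $a|e(y)|$
linear equations in~(a), and the inequality follows again. The coordinates of $\sigma(y)$
are independent, so Proposition~\ref{prp:sparse}(iii) gives
\[
\EE\,2^{\delta(y)/a}\le\EE\,4^{|\sigma(y)|}\le(1+3\cdot2^{-b})^{|I|}\le\exp(2^{28-b}D).
\qedhere
\]
\end{proof}

We call the system of Theorem~\ref{thm:detector} a \emph{detector}.

\section{Integer sums-of-squares formulas}\label{sec:main}

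In this section we write the function $[t\ne0]$ on $\FF_2^r$ as a sum of fluxes of the two
kinds now available. Gluing the corresponding systems and removing the nonzero moves with
label zero yields a consistent signing (Theorem~\ref{thm:system}), and with it our bound.

\subsection*{Set up}
Fix an integer $\ell\ge40$ and put
\begin{equation}\label{eq:parameters}
r=2^\ell,\qquad b=2\ell,\qquad\rho=A\ell^3,\qquad a=A^2\ell^5,\qquad
\varepsilon=4\ell/\rho .
\end{equation}
Here $A$ is a positive integer, independent of $\ell$, which we choose in the proof of
Theorem~\ref{thm:system}. Until then, implied constants do not depend on $A$.

For each power of two $D\le r$, divide $\{1,\dots,r\}$ into $r/D$ consecutive intervals of
length $D$. These are the \emph{blocks} of size $D$, and we number them from left to right.
A block is \emph{proper} if its size $D$ is less than $r$; it then lies in a unique block
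of size $2D$, its \emph{parent}. The sizes of the proper blocks add up to $r\ell$. For
$t\in\FF_2^r$ and a block $B$, let $t_B$ be the restriction of $t$ to $B$, and let
$t_{<B}\in\FF_2^r$ be obtained from $t$ by setting $t_i=0$ for all $i\ge\min B$. Given
linear maps $\psi_1,\dots,\psi_r:\FF_2^r\to\FF_2^\rho$, define
\[
\phi_B(t)=\big(\psi_i(t_{<B})\big)_{i\in B}\in\FF_2^{\rho|B|}.
\]

\begin{lem}\label{lem:hash}
The maps $\psi_i$ can be chosen with the following property. Let $B_1,B_2,\dots$ be the
blocks of some size $D$, and suppose that the first nonzero coordinate of
$t\in\FF_2^r\setminus\{0\}$ lies in $B_i$. Then, for $i<j\le r/D$, at most
$\varepsilon(j-i)$ of the vectors $\phi_{B_{i+1}}(t),\dots,\phi_{B_j}(t)$ are zero.
\end{lem}
\begin{proof}
Choose the maps independently and uniformly at random. Fix $D$, $i$ and $j$, and put
$n=j-i$. The $n$ vectors in question depend only on the restriction of $t$ to
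$B_i\cup\dots\cup B_{j-1}$, for which there are at most $2^{Dn}$ possibilities. For fixed
$t$ they are independent and uniformly distributed, because they are values of disjoint
sets of the random maps at nonzero vectors. So the probability of a failure for $(D,i,j)$
is at most
\[
2^{Dn}\,2^n\,2^{-\rho D\varepsilon n}\le2^{(2-4\ell)Dn}\le2^{2-4\ell}.
\]
There are at most $2r^2=2^{2\ell+1}$ triples $(D,i,j)$, and $2^{3-2\ell}<1$.
\end{proof}

Fix such maps. For a proper block $B$ of size $D$ with parent $P$, define a linear map
$\phi_B':\FF_2^r\to\FF_2^{2\rho D}\oplus\FF_2^D$ by
\[
\phi'_B(t)=\begin{cases}(\phi_P(t),0)&\text{if $B$ is the left half of $P$,}\\
(\phi_P(t),t_{P\setminus B})&\text{if $B$ is the right half of $P$.}\end{cases}
\]

\begin{lem}\label{lem:telescope}
For all $t\in\FF_2^r$ we have, in $\FF_2$,
\[
[t\ne0]=\sum_{i=1}^rt_i\,[\phi_{\{i\}}(t)=0]
+\sum_{B\text{ proper}}[t_B\ne0,\ \phi_B(t)=0,\ \phi_B'(t)\ne0].
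\]
\end{lem}
\begin{proof}
Put $Q_B=[t_B\ne0,\,\phi_B(t)=0]$, and let $R_B$ be the term of the second sum indexed by
$B$. Let $P$ be a block with left half $B_0$ and right half $B_1$. Since
$[t_P\ne0]=[t_{B_0}\ne0]+[t_{B_0}=0,\,t_{B_1}\ne0]$, we have
\[
Q_P=\sum_{B\in\{B_0,B_1\}}[t_B\ne0,\ \phi'_B(t)=0].
\]
If $\phi_B'(t)=0$, then $t_{<B}=t_{<P}$, so $\phi_B(t)$ is a subvector of $\phi_P(t)=0$.
Hence the term indexed by $B$ equals $Q_B+R_B$. Now start from $P=\{1,\dots,r\}$, for which
$Q_P=[t\ne0]$, and expand repeatedly until the only terms $Q_B$ left have $|B|=1$.
\end{proof}

\begin{thm}\label{thm:system}
There is a choice of $A$ such that for every $\ell\ge40$ there is a system $(L_y')_{y\in M}$
of dimension $O(r\ell^{17})$ which has a consistent signing and satisfies
\[
\EE\,2^{-\dim L_y'}\le2^{1-r/(2a)}.
\]
\end{thm}
\begin{proof}
We glue two kinds of signed system over $\FF_2^r$. For each $i\le r$,
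Corollary~\ref{cor:test} gives a regular system labelled by $\FF_2\oplus\FF_2^\rho$, of
dimension $O(\rho^3)$, with an $\FF_2$-valued register $p$ for $v[u=0]$. The signing that
takes the value $p(y)v$ on a move from $y$ with label $(v,u)$ has flux $v[u=0]$. We give
this system the input $(t_i,\phi_{\{i\}}(t))$.

For each proper block $B$, of size $D$ say, we take a detector with input
$(t_B,\phi_B(t),\phi_B'(t))$. Its label space has dimension $(3\rho+2)D\le5\rho D$, so its
parameter $\kappa$ is at most $5D/(A\ell^2)$, and the assumptions~\eqref{eq:hyp} hold.

Let $(L_y)_{y\in M}$ be the glued system. By Lemmas~\ref{lem:glue}
and~\ref{lem:telescope}, it has a signing whose flux along a move with label $t$ is
$[t\ne0]$. Write $\delta_B(y)$ for the defect of the detector of $B$ at the corresponding
component of $y$, and say that $B$ is active at $y$ if that component is active.
Lemma~\ref{lem:glue} gives
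\begin{equation}\label{eq:dimL}
\dim L_y\ge r-\sum_B\delta_B(y).
\end{equation}

Call $y$ \emph{tame} if, for every block size $D<r$ and every $j\le r/D$, at most
$\varepsilon(r/D+j)$ of the first $j$ blocks of size $D$ are active at $y$.

\emph{Claim:} Every move from a tame point ends at a tame point.

Let $(y,d)$ be such a move, with label $t$. We use Theorem~\ref{thm:detector}(ii). If
$t=0$, then the same blocks are active at $y$ and at $y+d$. Otherwise, let $B_1,B_2,\dots$
be the blocks of size $D$, and let $B_i$ contain the first nonzero coordinate of $t$. For
$B\in\{B_1,\dots,B_i\}$ we have $t_{<B}=0$, so $\phi_B(t)$ and $\phi_B'(t)$ vanish, and $B$
is active at $y+d$ exactly when it is active at $y$. This gives the required bound for
$j\le i$. A later block $B$ can be active at $y+d$ only if $\phi_B(t)=0$, because the
reverse move also has label $t$. So for $j>i$, Lemma~\ref{lem:hash} shows that at most
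$\varepsilon(r/D+i)+\varepsilon(j-i)$ of $B_1,\dots,B_j$ are active at $y+d$. This proves
the claim.

Next we deal with the moves that have label zero. Collect the linear maps $k$ of all the
detectors into one map $k:M\to\FF_{2^b}^{\,I}$, where now $|I|\le2^{26}r\ell\le2^b$. Let
$y$ be tame, and let $(y,d)$ be a move with label zero and $d\ne0$. The components of $d$
in the regular systems vanish, so $k(d)\ne0$ by Theorem~\ref{thm:detector}(iii). For each
of the $\ell$ sizes $D<r$, at most $2\varepsilon r/D$ blocks of size $D$ are active, and
each of these contributes $O(D)$ to $|k(d)|$. Each inactive block contributes
$O(D/(A\ell^2))$. Since $\varepsilon=4/(A\ell^2)$, we obtain $|k(d)|\le W$ for a number
$W=O(r/(A\ell))$ that does not depend on the move.

The number of vectors of weight at most $W$ in $\FF_{2^b}^{\,I}$ is at most
\[
(1+2^b|I|)^W\le2^{3bW}=2^{O(r/A)}.
\]
We now fix $A$ so large that this is less than $2^{r/2}$ for all $\ell\ge40$. A random
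linear map $\FF_{2^b}^{\,I}\to\FF_2^{r/2}$ vanishes at a given nonzero vector with
probability $2^{-r/2}$. So there is such a map $\pi$ that vanishes at no nonzero vector of
weight at most $W$. Define
\[
L_y'=\begin{cases}\{d\in L_y:\pi(k(d))=0\}&\text{if $y$ is tame,}\\
\{0\}&\text{otherwise.}\end{cases}
\]
The condition $\pi(k(d))=0$ does not involve $y$, so the claim shows that $(L_y')$ is a
system. Each of its moves with $d\ne0$ has a nonzero label, and hence has flux $1$. So our
signing restricts to a consistent signing of $(L_y')$.

We have
\begin{equation}\label{eq:dimL'}
\dim L_y'\ge r/2-\sum_B\delta_B(y)\qquad\text{for all $y\in M$.}
\end{equation}
For tame $y$ this follows from~\eqref{eq:dimL}. If $y$ is not tame, then for some $D$ more
than $\varepsilon r/D$ blocks of size $D$ are active. Each of them has
$\delta_B(y)\ge\rho D$ by Theorem~\ref{thm:detector}(ii). So
$\sum_B\delta_B(y)>\varepsilon\rho r>r$, and the right-hand side of~\eqref{eq:dimL'} is
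negative.

The random variables $\delta_B(y)$ are independent. Hence~\eqref{eq:dimL'} and
Theorem~\ref{thm:detector}(iv) give
\begin{align*}
\EE\,2^{-\dim L_y'}&\le\EE\,2^{-(\dim L_y')/a}
\le2^{-r/(2a)}\prod_B\EE\,2^{\delta_B(y)/a}\\
&\le2^{-r/(2a)}\exp(2^{28-b}r\ell)\le2^{1-r/(2a)},
\end{align*}
where the last step uses $\ell\ge40$. Finally, $A$ is now an absolute constant, so
\[
\dim M=r+O(r\rho^3)+O(r\ell a^3b)=O(r\ell^{17}).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $n$,
\[
\NZ(n)\le n^{2-c/(\log\log n)^{22}} .
\]
\end{thm}
\begin{proof}
Choose $C\ge1$ such that the systems of Theorem~\ref{thm:system} have dimension at most
$C2^\ell\ell^{17}$. Given a large $n$, let $\ell\ge40$ be the largest integer with
$C2^\ell\ell^{17}\le\log n$. The corresponding space $M$ has $|M|\le n$. So
Proposition~\ref{prp:formula} and~\eqref{eq:tiling} give
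\[
\NZ(n)\le8n^2\,2^{-r/(2a)}.
\]
By the choice of $\ell$ we have $\ell\le\log\log n$ and $\log n=O(r\ell^{17})$. Since
$a=A^2\ell^5$, there is a constant $c>0$ such that
$r/(2a)\ge2c\log n/(\log\log n)^{22}$. For large $n$, half of this lower bound exceeds $3$,
which absorbs the factor $8$.
\end{proof}

\begin{cor}
Let $\gamma>0$. For all sufficiently large $n$ there is an identity~\eqref{eq:sos}, valid
over every commutative ring, with $N\le n^2\,2^{-(\log n)^{1-\gamma}}$.
\end{cor}
\begin{proof}
We have $c\log n/(\log\log n)^{22}\ge(\log n)^{1-\gamma}$ for large $n$, and a polynomial
identity over $\ZZ$ holds over every commutative ring.
\end{proof}

\begin{rmk}
In an integer identity~\eqref{eq:sos}, each product $X_iY_j$ occurs in exactly one of the
forms, with coefficient $\pm1$. Recording the index of that form and the sign gives a
consistently signed intercalate matrix (see \cite[\S2.1]{ZZ2}). So
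Theorem~\ref{thm:main} also says that there are consistently signed $n\times n$ intercalate
matrices in which a colour occurs, on average, at least $n^{c/(\log\log n)^{22}}$ times.
\end{rmk}

\section{Conjecture}\label{sec:conj}

The exponent in Theorem~\ref{thm:main} tends to $2$, though very slowly. We expect that it
can be bounded away from $2$, but we have not proved this.

\begin{conj}
There is $\gamma>0$ such that $\NZ(n)=O(n^{2-\gamma})$.
\end{conj}

By Proposition~\ref{prp:formula} and~\eqref{eq:tiling}, it would be enough to find, for
each large power of two $r$, a consistently signed system of dimension $O(r)$ with
$\EE\,2^{-\dim L_y}\le2^{-r}$. A better choice of the parameters~\eqref{eq:parameters}
cannot achieve this. The subspaces in Theorem~\ref{thm:system} have dimension at most $r$,
while the detectors use at least $r$ dimensions for each of the $\log r$ block sizes. A
proof along these lines would have to share dimensions between different scales.

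\end{document}
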